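\documentclass[leqno,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pf}{\par\smallskip\textit{Proof.}\ }
\newcommand{\qed}{\hfill$\square$\par}
\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\para}{\par\medskip\refstepcounter{para}\textbf{\thepara}\ }
\newcommand{\sect}[1]{\par\bigskip\refstepcounter{section}%
\textbf{\thesection. #1}\par\medskip}

\begin{document}

{\footnotesize\noindent Running head: Addition and cubes\hfill December 2026

\noindent Math.\ Subj.\ Class.\ (2020): 03B25, 11U05, 11G05}

\vspace{2cm}

\begin{center}
{\Large Diagonal cubic equations and\\[1ex]
the definability of multiplication in rings of integers}
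\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small\textbf{Abstract.} Multiplication of integers is first-order definable
from addition, the constant $1$ and the set of cubes, without the ordering. In
particular, the theory of the integers with addition and cubes is undecidable.
The same holds, with coefficients, for the integers of any number field. The
reason is that the non-vanishing of an arbitrary polynomial can be expressed by
a system of diagonal cubic equations.}
\end{quote}

\bigskip
\textbf{Introduction.}
\medskip

Write $\OO$ for the ring of integers of a number field $K$. Consider the
structure on $\OO$ given by addition, the constants $0$ and $1$, multiplication
by each fixed element of $\OO$, and a predicate for the cubes; we call it
$\OO_{\rm cub}$. For $K=\Q$ this amounts to $(\Z;+,0,1,\{n^3:n\in\Z\})$. The
logical form of \textsl{B\"uchi's problem for cubes} asks whether multiplication
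can be recovered in this structure, and whether its theory, in particular its
positive existential theory, is undecidable (see \cite{PV}, and \cite{PPV} for a
survey).

When the ordering of $\Z$ is available, one can speak of consecutive $k$-th
powers, and taking differences gives a first-order definition of multiplication
(Putnam \cite{Putnam}, B\"uchi \cite{Buchi}; see \cite{Bacik} for recent work on
fragments). For even $k$ the ordering comes for free, by the solution of
Waring's problem. For odd $k$ the set of powers is symmetric and this argument
does not apply. Pheidas and Vidaux \cite{PV} reduce the problem to a conjecture
on sequences of $k$-th powers with constant $k$-th difference. Its analogue for
cubes of polynomials is known \cite{PV2}, Pasten \cite{Pasten} derives it over
number fields from a conjecture of Vojta, and Xiao \cite{Xiao} has announced a
proof for squares in $\Z$. For cubes in $\Z$ the conjecture is open, and as far
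as we know so was the decidability of the full first-order theory. We settle the
first-order question unconditionally:

\medskip
\textbf{Theorem.} \textsl{For every number field $K$, including $K=\Q$:}

\textsl{(i) multiplication is definable in $\OO_{\rm cub}$ by a universal
formula;}

\textsl{(ii) the positive $\forall\exists$-theory of $\OO_{\rm cub}$ is
undecidable.}

\medskip
\noindent Call a set $S\subseteq\OO^n$ \textsl{diagonal} if it consists of those
$a\in\OO^n$ for which a finite system
\[
c_{i1}t_1^3+\dots+c_{ir}t_r^3=\ell_i(a)\qquad(i=1,\dots,k)
\]
has a solution $t\in\OO^r$. Here the $c_{ij}$ lie in $\OO$, and the $\ell_i$ are
polynomials over $\OO$ of degree at most one. The theorem comes from the
following fact about such systems.

\medskip
\textbf{Proposition.} \textsl{For every $f\in\OO[X_1,\dots,X_n]$, the set
$\{a\in\OO^n: f(a)\neq0\}$ is diagonal. For fixed $K$, a defining system can be
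computed from $f$.}

\medskip
Thus no algorithm decides whether a given system of diagonal cubic forms
represents every point of a given affine lattice. We do not prove the same for a
single point: the existential form of B\"uchi's problem for cubes remains open.

The proof uses the elliptic curve $x^3+y^3=9z^3$ twice. First, R\'emond's
uniform version of Faltings' theorem \cite{Remond} lets us express that a vector
is proportional to $(x^3,z^3)$ for a point of this curve. Garcia-Fritz and
Pasten \cite{GFP} apply R\'emond's theorem in a related way to arithmetic
progressions on elliptic curves. Secondly, we pass from proportionality to
multiplication modulo $z^3$. For this we use that the ratio of a local parameter
at $nQ$ and at $Q$ is congruent to $n$, a technique employed for Hilbert's Tenth
Problem by Poonen \cite{Poonen} and by Cornelissen, Pheidas and Zahidi
\cite{CPZ}.

\sect{Lemmas on sums of cubes}

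Fix a $\Z$-basis $\omega_1,\dots,\omega_D$ of $\OO$.

\para\label{closure}\textbf{Lemma.} \textsl{Any set defined by existential
quantifiers over $\OO$ followed by a conjunction of conditions ``$\ell=0$'' and
``$\ell$ is a cube'', with each $\ell$ of degree at most one over $\OO$, is
diagonal. A defining system can be computed from the formula.}

\pf Any $y\in\OO$ is congruent modulo $6$ to $\sum\omega_ks_k^3$ for some
$s_k\in\Z$, because $s^3\equiv s\bmod 6$ in $\Z$. Moreover
$6b=(b+1)^3+(b-1)^3-2b^3$. So the form
\[
t_1^3+t_2^3-2t_3^3+\omega_1s_1^3+\dots+\omega_Ds_D^3
\]
maps onto $\OO$. Substitute a copy of it, in new unknowns, for each quantified
variable, and replace ``$\ell$ is a cube'' by $\ell=t^3$. \qed

\medskip
In particular, diagonal relations are closed under conjunction, existential
quantification and substitution of polynomials of degree at most one.
Congruences between such polynomials to a fixed modulus are diagonal.

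\para\label{sums}\textbf{Lemma.} \textsl{For every $\xi\in\OO$ there are
rational integers $n_{k1},n_{k2},n_{k3}$, all congruent to $1$ modulo $3$, with}
\[
162\,\xi=\sum_{k=1}^D\omega_k\,(n_{k1}^3-2n_{k2}^3+n_{k3}^3-54).
\]

\pf Apply the identity $(3b+4)^3-2(3b+1)^3+(3b-2)^3=162b+54$ to each coordinate
$b$ of $\xi$. \qed

\sect{Lemmas on the curve $x^3+y^3=9z^3$}

Let $E$ be this plane cubic, with the flex $0=(1:-1:0)$ as origin. Negation
exchanges $x$ and $y$. The $3$-torsion points are the flexes, that is, the
points with $xyz=0$. The three points with $z=0$ are collinear and include $0$,
so they form a subgroup. All this remains true modulo any prime $p\ne3$, where
$E$ has good reduction. Put
\[
P=(1:2:1),\qquad \tau=z/x,\qquad \sigma=\tau^3 .
\]
The map $\sigma:E\to\PP^1$ has degree $9$. Over $\overline{\Q}$ it is the
quotient by the group $G\cong(\Z/3)^2$ which multiplies the coordinates by cube
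roots of unity. It has ramification index $3$ at every point above
$\Sigma=\{0,\frac19,\infty\}$, and is unramified elsewhere. Finally, let
\[
\CC=\{(X,Z)\in\OO^2:\ X,\ Z \text{ and } 9Z-X\text{ are cubes in }\OO\}.
\]
If $(X,Z)\in\CC$ and $X\neq0$, then $Z/X\in\sigma(E(K))$.

\para\label{points}\textbf{Lemma.} \textsl{(i) Every $Q\in E(\Q)$ has unique
coprime integer coordinates with $x\equiv1\bmod3$. The vector
$w(Q):=(x^3,z^3)$ lies in $\CC$ and has coprime entries.}

\textsl{(ii) The point $P$ has infinite order.}

\pf (i) If $3\mid x$, then $3\mid y$, so $27\mid 9z^3$ and $3\mid z$. A prime
dividing $x$ and $z$ also divides $y$. Hence for coprime coordinates, $x$ is
prime to $3z$, and the congruence fixes the sign.

(ii) Cubing permutes $\F_5$, so $\#E(\F_5)=6$, and the torsion of $E(\Q)$ embeds
in this group. There is no rational point of order two, since $9/2$ is not a
cube. If $P$ were torsion we would therefore have $3P=0$; but $P$ is not a
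flex. \qed

\medskip
We use the following case of the main theorem of \cite{Remond}. \textsl{Let $A$
be an abelian variety over $\overline{\Q}$ with a symmetric ample line bundle,
and let $\Gamma\subseteq A(\overline{\Q})$ be a finitely generated subgroup. If
an irreducible curve $Y\subseteq A$ is not a translate of an elliptic curve,
then $\#(Y\cap\Gamma)$ is bounded in terms of $A$, the line bundle, the rank of
$\Gamma$ and the degree of $Y$.}

\para\label{rigid}\textbf{Lemma.} \textsl{There is an integer $N=N(K)$ with the
following property. If $f,g\in K[T]$ have degree at most three and
$(f(i),g(i))\in\CC$ for $i=0,\dots,N$, then $f$ and $g$ are linearly dependent
over $K$.}

\pf Suppose they are independent; we shall bound $N$. The map
$\rho=g/f:\PP^1\to\PP^1$ is non-constant, of degree at most three.

There is $a\in\overline{\Q}$ with $\rho(a)\in\Sigma$ at which $\rho$ has
ramification index $1$ or $2$. Indeed, if $\deg\rho\le2$, then any finite point
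of $\rho^{-1}(\Sigma)$ will do, and this set has at least three elements. If
$\deg\rho=3$, then by Riemann--Hurwitz at most two points are totally ramified.
Some fibre over $\Sigma$ then has at least two points, and we take a finite one.
As $\rho^{-1}(\Sigma)$ has at most nine elements and contains $a$, we can also
choose $h\in\{1,\dots,9\}$ with $\rho(a+h)\notin\Sigma$.

Let $V\subset\PP^1\times\PP^1$ be the image of
$T\mapsto(\rho(T),\rho(T+h))$, and let $Y\subset E\times E$ be its preimage
under $\sigma\times\sigma$. The bidegree of $V$ is at most $(3,3)$. So the
number of irreducible components of $Y$ and their degrees are bounded by
absolute constants. Each component maps onto $V$.

No component $Y_0$ is a translate of an elliptic curve. For otherwise the two
projections $Y_0\to E$, being non-constant, are unramified. The two coordinate
functions $u,v$ of $V$, viewed as maps $Y_0\to\PP^1$, then have ramification
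index $3$ above $\Sigma$ and $1$ elsewhere. Let $\widetilde V$ be the
normalization of $V$, let $b\in\widetilde V$ be the image of $a$, and let
$c\in Y_0$ lie above $b$. The index of $u$ is $3$ at $c$. At $b$ it divides the
index of $\rho$ at $a$, so it is $1$ or $2$. Hence $Y_0\to\widetilde V$ is
ramified at $c$, and so is $v$. This contradicts
$v(c)=\rho(a+h)\notin\Sigma$.

By the theorems of Mordell--Weil and R\'emond, $Y$ contains at most $c_K$ points
of $E(K)^2$, where $c_K$ depends only on $K$. On the other hand, at least $N-14$
integers $i$ satisfy $0\le i\le N-9$ and $f(i)f(i+h)\ne0$. Each gives a point
$(Q,Q')\in Y\cap E(K)^2$ with $\sigma(Q)=\rho(i)$ and $\sigma(Q')=\rho(i+h)$.
A point arises from at most three values of $i$. Therefore $N\le3c_K+14$. \qed

\para\label{lines}\textbf{Lemma.} \textsl{There is a diagonal relation
$\Lambda(w,u)$ between vectors $w,u\in\OO^2$ such that}

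\textsl{(i) $\Lambda(w,u)$ implies $\det(w,u)=0$;}

\textsl{(ii) $\Lambda(w,bw)$ holds for all $w\in\CC$ and $b\in\OO$.}

\pf Let $\Lambda(w,u)$ say that there are $u',u''\in\OO^2$ for which
\[
v(T)=wT^3+3uT^2+u'T+u''
\]
satisfies $v(i)\in\CC$ for $i=0,\dots,N$. This is diagonal by \ref{closure}. By
\ref{rigid}, the two coordinates of such a $v$ are linearly dependent
polynomials. All coefficients of $v$ therefore lie on one line through the
origin, which gives (i). For (ii) take $v(T)=(T+b)^3w$. \qed

\para\label{lattes}\textbf{Lemma.} \textsl{For every integer $n\equiv1\bmod3$
there are $A_n,B_n\in\Z[S]$ with $A_n(0)=n^3$ and $B_n(0)=1$ such that}
\[
\sigma\circ[n]=\sigma\,\frac{A_n(\sigma)}{B_n(\sigma)} .
\]

\pf An element $\gamma\in G$ is a group automorphism of $E$ followed by
translation by $\gamma(0)$. This point has $z=0$, so it is killed by $3$, and
$\gamma$ commutes with $[n]$. Thus $\sigma\circ[n]$ is $G$-invariant. Being
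defined over $\Q$, it equals $F_n(\sigma)$ for some $F_n\in\Q(S)$.

The function $\tau$ is a local parameter at $0$. We claim that the expansion
$\tau\circ[n]=n\tau+\cdots$ lies in $\Z[[\tau]]$. For $p\ne3$ the cubic is
smooth over $\Z_p$ and $\tau$ is a parameter along the zero section, so the
coefficients are $p$-integral. For $p=3$, we integrate the invariant
differential $(1-9\tau^3)^{-2/3}d\tau$ to get the formal logarithm
\[
L(\tau)=\tau+\sum_{j\ge1}\frac{3^j\cdot2\cdot5\cdots(3j-1)}{j!\,(3j+1)}\,
\tau^{3j+1}.
\]
Its coefficients are $3$-integral and the first is $1$. Hence the inverse series
is $3$-integral too, and so is $\tau\circ[n]=L^{-1}(nL(\tau))$. This proves the
claim.

Cubing, we find that $F_n(S)/S$ lies in $\Z[[S]]$ and has constant term $n^3$.
Now use Fatou's lemma \cite{Fatou}: a rational function whose Taylor series has
integer coefficients is a quotient $A/B$ with $A,B\in\Z[S]$ and $B(0)=1$. \qed

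\para\label{congr}\textbf{Lemma.} \textsl{Let $Q\in E(\Q)$ have $w(Q)=(d,m)$
with $|m|>1$, and let $n\equiv1\bmod3$. Then there are $\alpha,\beta,\gamma\in\Z$
with}
\[
(\alpha,\gamma)\in\Z\,w(nQ),\qquad(\beta,\gamma)\in\Z\,w(Q),\qquad
\alpha\equiv1,\quad\beta\equiv n^3\pmod m .
\]

\pf Let $k$ bound the degrees of $A_n$ and $B_n$. The integers
$a=d^kA_n(m/d)$ and $b=d^kB_n(m/d)$ satisfy $b\equiv d^k$ and $a\equiv n^3b$
modulo $m$. So $db$ is prime to $m$; in particular $b\ne0$, and
$\sigma(nQ)=ma/db$. Choose $r\in\Z$ with $dbr\equiv1\bmod m$, and put
\[
\alpha=dbr,\qquad\beta=dar,\qquad\gamma=mar .
\]
The congruences hold, and $\gamma=\sigma(nQ)\alpha=\sigma(Q)\beta$. Since
$w(nQ)$ and $w(Q)$ have coprime entries, the two vectors are integer multiples
of them. \qed

\medskip
For $w=(X,Z)\in\OO^2$ with $X\ne0$, define the ideal
\[
\m(w)=\OO\cap\frac ZX\,\OO .
\]
If $w=w(Q)=(d,m)$, then $\m(w)=m\OO$. The last lemma provides moduli which are
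never the unit ideal, but can be chosen prime to any given non-zero integer.

\para\label{moduli}\textbf{Lemma.} \textsl{There is a diagonal set
$W\subseteq\CC$ such that}

\textsl{(i) every $w\in W$ has non-zero entries and satisfies $\m(w)\ne\OO$;}

\textsl{(ii) for every non-zero $e\in\Z$ there is $Q\in E(\Q)$ such that
$w(Q)=(d,m)$ lies in $W$ and $m$ is prime to $e$.}

\pf By Siegel's theorem (\cite{Silverman}, IX.3), the non-constant function
$1/\sigma$ takes a value in $\OO$ at only finitely many points of $E(K)$. Let
$\mathcal B\subset K$ be the set of finite values of $\sigma$ at these points.

The group $E(\Q_3)$ has an open subgroup $U\cong\Z_3$ of finite index
(\cite{Silverman}, VII.6.3). As $\sigma(P)=1$, we can shrink $U$ so that
$\sigma$ takes values in $\Z_3^\times$ on $P+U$. Choose a positive multiple $r$
of $3$ with $rP\in U$. By \ref{points}(ii) there is $n_0\equiv1\bmod r$ such
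that $s_0=\sigma(n_0P)\notin\mathcal B$. Let $q\ge3$ be a power of $3$ so large
that $s_0+q\,(\OO\otimes\Z_{(3)})$ does not meet $\mathcal B$. Let $c\in\Z$ be
congruent to $s_0$ modulo $q$; it is prime to $3$. Put
\[
W=\{(X,Z)\in\CC:\ X\equiv1\bmod3,\quad Z\equiv cX\bmod q\}.
\]

If $w=(X,Z)\in W$, then $X$ and $Z$ are prime to $3$, and $Z/X$ is a value of
$\sigma$ on $E(K)$ outside $\mathcal B$. So $X/Z\notin\OO$, which means that
$1\notin\m(w)$. This proves (i).

By continuity there is $k$ such that $\sigma(nP)\equiv s_0\bmod q$ for all
$n\equiv n_0\bmod 3^kr$. For these $n$ we have $w(nP)\in W$. Since $n_0$ is
prime to $3^kr$, we can choose such an $n$ prime to $\#E(\F_p)$ for every prime
$p\ne3$ dividing $e$. Take $Q=nP$. Modulo such a $p$, the point $P$ is a
multiple of $Q$, and $P$ lies outside the subgroup $z=0$. Hence so does $Q$, and
$p\nmid m$. We have already seen that $3\nmid m$. \qed

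\sect{Proof of the proposition}

For $w\in W$ and $\alpha,\beta\in\OO$, write $\alpha\sim\beta$ for the relation
\[
\exists\,a\in\OO:\ \Lambda(w,(a,\alpha-\beta)).
\]
We define two relations which will express $\zeta\equiv\xi\eta\bmod\m(w)$. The
first, $M_0(w;\xi,\eta,\zeta)$, is designed for the case where $\xi$ is the cube
of a rational integer congruent to $1$ modulo $3$. It says that there are
$w'=(X',Z')\in\OO^2$ and $\alpha_i,\beta_i,\gamma_i\in\OO$ $(i=1,2)$ with
\[
\left\{\begin{array}{cl}
(1)& w\in W\ \text{ and }\ X'\equiv1\bmod 3,\\[.5ex]
(2)& \Lambda(w',(\alpha_i,\gamma_i))\ \text{ and }\
     \Lambda(w,(\beta_i,\gamma_i))\quad(i=1,2),\\[.5ex]
(3)& \alpha_1\sim1,\quad\beta_1\sim\xi,\quad\alpha_2\sim\eta,\quad
     \beta_2\sim\zeta .
\end{array}\right.
\]
The second, $M(w;\xi,\eta,\zeta)$, says that there are
$b,\xi_{kj},\zeta_{kj}\in\OO$ $(1\le k\le D$, $1\le j\le3)$ with
\[
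\left\{\begin{array}{cl}
(4)& M_0(w;\xi_{kj},\eta,\zeta_{kj})\ \text{ for all }k,j,\\[.5ex]
(5)& 162\,\xi=\sum_k\omega_k(\xi_{k1}-2\xi_{k2}+\xi_{k3}-54),\\[.5ex]
(6)& 162\,\zeta\sim\sum_k\omega_k(\zeta_{k1}-2\zeta_{k2}+\zeta_{k3}-54\eta),
     \\[.5ex]
(7)& 162\,b\sim1 .
\end{array}\right.
\]
Both relations are diagonal, by \ref{closure}, \ref{lines} and \ref{moduli}.

\para\label{sound}\textbf{The relation $M$ implies
$\zeta\equiv\xi\eta\bmod\m(w)$.} Write $w=(X,Z)$ and $s=Z/X$, so that $s\neq0$.
If $\alpha\sim\beta$, then $\alpha-\beta=sa$ for some $a\in\OO$ by
\ref{lines}(i), hence $\alpha\equiv\beta\bmod\m(w)$.

Suppose that (1)--(3) hold. Then $X'\ne0$; put $s'=Z'/X'$. Condition (2) gives
$s'\alpha_i=\gamma_i=s\beta_i$ for $i=1,2$, whence
\[
\alpha_1\beta_2=\alpha_2\beta_1 .
\]
Reducing this equality by means of (3), we get $\zeta\equiv\xi\eta$. So $M_0$
implies the congruence.

Now suppose that (4)--(7) hold. Then $\zeta_{kj}\equiv\xi_{kj}\eta$, so (5) and
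(6) give $162\,\zeta\equiv162\,\xi\eta$. By (7), the factor $162$ can be
cancelled.

\para\label{complete}\textbf{The converse holds for suitable $w$.} Let
$w=w(Q)=(d,m)\in W$, where $Q\in E(\Q)$ and $m$ is prime to $6$. Then $|m|>1$ by
\ref{moduli}(i). If $\alpha-\beta=bm$ with $b\in\OO$, then
$(bd,\alpha-\beta)=bw$. So by \ref{lines}(ii), the relation $\sim$ is exactly
congruence modulo $m\OO$.

Let $n\equiv1\bmod3$ and $\eta\in\OO$. Take $w'=w(nQ)$, let
$(\alpha_1,\beta_1,\gamma_1)$ be the triple from \ref{congr}, and let
$(\alpha_2,\beta_2,\gamma_2)$ be $\eta$ times this triple. Condition (1) follows
from \ref{points}(i), condition (2) from \ref{lines}(ii), and (3) holds with
$\xi=n^3$ and $\zeta=n^3\eta$. Thus $M_0(w;n^3,\eta,n^3\eta)$ holds.

Finally, let $\xi,\eta,\zeta\in\OO$ satisfy $\zeta\equiv\xi\eta\bmod m$. With
the integers $n_{kj}$ of \ref{sums}, put $\xi_{kj}=n_{kj}^3$ and
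$\zeta_{kj}=n_{kj}^3\eta$. These satisfy (4)--(6), and (7) is solvable because
$m$ is prime to $6$. Hence $M(w;\xi,\eta,\zeta)$ holds.

\para\textbf{The condition $f(a)\ne0$ is diagonal.} Write the evaluation of $f$
at $a$ as a list of equations in unknowns $y_1,\dots,y_r$. The $i$-th equation
sets $y_i$ equal to a coordinate of $a$, to a constant, or to the sum or product
of two earlier unknowns, and the last unknown gets the value $f(a)$. Replace
every equation $y_i=y_jy_k$ by $M(w;y_j,y_k,y_i)$, always with the same $w$, and
add the conditions
\[
w\in W,\qquad M(w;y_r,y,1).
\]
Let $S$ be the set of $a$ for which the result has a solution
$w,y,y_1,\dots,y_r$. It is diagonal. The systems for $W$ and $M$ depend only on
$K$, so by \ref{closure} a system for $S$ can be computed from $f$.

If $a\in S$, then \ref{sound} and induction give $y_r\equiv f(a)\bmod\m(w)$, and
then $f(a)y\equiv1\bmod\m(w)$. Since $\m(w)\ne\OO$, it follows that $f(a)\ne0$.

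Conversely, suppose that $f(a)\ne0$. Apply \ref{moduli}(ii) with
$e=6\,N_{K/\Q}(f(a))$, and take $w=w(Q)$. Give the $y_i$ their true values, and
let $y$ be an inverse of $f(a)$ modulo $m\OO$. All conditions hold by
\ref{complete}, so $a\in S$. \qed

\sect{Proof of the theorem and discussion}

\para\textbf{Definability.} Apply the proposition to $f=X_3-X_1X_2$. A diagonal
system is a system of linear equations in unknowns that are required to be
cubes. So $\zeta\ne\xi\eta$ is expressed by a positive existential formula of
$\OO_{\rm cub}$. The negation of this formula proves (i).

\para\textbf{Undecidability.} Given $f$, compute a positive existential formula
$\varphi_f(a)$ which defines $f(a)\ne0$. The sentence $\forall a\,\varphi_f(a)$
holds in $\OO_{\rm cub}$ exactly when $f$ has no zero in $\OO^n$. No algorithm
decides whether a polynomial over $\OO$ has such a zero. For $\Z$ this is the
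theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Davis}. In general it
is due to Koymans and Pagano \cite{KP} and to Alp\"oge, Bhargava, Ho and
Shnidman \cite{ABHS}. This proves (ii). \qed

\medskip
\textbf{Remarks.} (i) By the four squares theorem, the ordering is definable in
$\Z_{\rm cub}$. The constant $1$ is needed for this, as $n\mapsto-n$ preserves
addition and cubes. It is not needed for undecidability. Put a variable $u$ in
place of $1$ in the formula for multiplication, and require the result to define
a bi-additive operation on $\Z$ with neutral element $u$. This first-order
condition holds precisely for $u=\pm1$, and the two values are exchanged by an
automorphism. So the theory of $(\Z;+,\{n^3:n\in\Z\})$ is undecidable.

\smallskip
(ii) The existential form of B\"uchi's problem for cubes would follow if the set
$\zeta=\xi\eta$ were diagonal, as its complement is. For fixed $w$ as in
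\ref{complete}, the relation $M$ depends only on residue classes. To deduce an
equality one would have to force the modulus to be large compared with $\xi$,
$\eta$ and $\zeta$, and we do not know how to do this by diagonal equations.

\smallskip
(iii) For $k\ge4$ a smooth curve $x^k+y^k=cz^k$ has only finitely many rational
points, so it supplies only finitely many moduli. Is multiplication in $\Z$
definable from addition, $1$ and the fifth powers?

\begin{small}
\renewcommand{\refname}{\normalsize References}
\end{small}

\end{document}
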